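\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}

\title[Horocycle-invariant measures on foliations]{Horocycle-invariant measures on foliations by hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alcalde Cuesta, Dal'Bo, Mart\'inez and Verjovsky proved that the horocycle flow of a minimal Riemannian foliation by hyperbolic surfaces is strictly ergodic. They asked whether the same holds for every minimal foliation with a unique transverse invariant measure. We classify the horocycle-invariant measures of any smooth foliation, minimal or not, whose transverse Lyapunov exponents lie below a sharp threshold: they correspond to the harmonic measures, and to the transverse invariant measures when the exponents vanish. This answers the question affirmatively in codimension one and for all transversely conformal foliations. In every codimension at least three, we construct a smooth counterexample.
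\end{abstract}

\section{Introduction and motivation}

On a closed hyperbolic surface the horocycle flow is minimal, by a theorem of Hedlund \cite{Hedlund}, and uniquely ergodic, by a theorem of Furstenberg \cite{Furstenberg}. A flow with both properties is called \emph{strictly ergodic}. If $\F$ is a foliation of a closed manifold $M$ by hyperbolic surfaces, the geodesic and horocycle flows $g_t$ and $h^\pm_s$ of the leaves generate an action of $G=PSL(2,\R)$ on $\hat M=T^1\F$, and one can ask for the invariant measures of $h_s^+$. Both classical theorems may fail, even if $\F$ is minimal. The main positive results on unique ergodicity that we know of are the following.

\begin{enumerate}
\item Homogeneous foliations are covered by Ratner's classification \cite{Ratner91}.
\item Flat projective bundles were treated by Bonatti and G\'omez-Mont \cite{BGM}, and by Bonatti, Eskin and Wilkinson \cite{BEW} under a simplicity assumption on the top Lyapunov exponent.
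\item Alcalde Cuesta, Dal'Bo, Mart\'inez and Verjovsky \cite[Theorem 1]{ADMV} proved strict ergodicity for minimal Riemannian foliations, using a criterion of Coud\`ene \cite{Coudene}.
\end{enumerate}

A minimal Riemannian foliation has a unique transverse invariant measure up to scale \cite{Matsumoto}. This led the authors of \cite{ADMV} to the following problem.

\begin{question}[{\cite[Question 1]{ADMV}}]
Does uniqueness of the transverse invariant measure of a minimal foliation by hyperbolic surfaces imply unique ergodicity of its horocycle flow?
\end{question}

Our first result replaces the Riemannian hypothesis by a bound on exponents. Let $m$ be the codimension of $\F$, and let $\M^+$ be the set of probability measures invariant under both $g_t$ and $h^+_s$. Let $\chi_1\geq\dots\geq\chi_m$ be the Lyapunov exponents of the linear holonomy along $g_{-t}$, the flow that expands the orbits of $h_s^+$. Put
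\[
\lambda=\sup_{\mu\in\M^+}\int\max(\chi_1,0)\,d\mu,\qquad
\sigma=\inf_{\mu\in\M^+}\int\sum_{j=1}^m\chi_j\,d\mu,\qquad
\kappa=m\lambda-\sigma .
\]
Then $\kappa\geq0$, and $\kappa=0$ when all the exponents vanish.

\begin{theorem}\label{thm:rigidity}
Let $\F$ be a smooth foliation of a closed manifold by hyperbolic surfaces, and let $\nu$ be an $h^+_s$-invariant probability measure.
\begin{enumerate}
\item[(i)] If $\kappa<1$, then $\nu$ is invariant under the geodesic flow. Thus the invariant measures of $h_s^+$ correspond to the harmonic measures of $\F$.
\item[(ii)] If $\kappa=0$, then $\nu$ is invariant under $PSL(2,\R)$. Thus the invariant measures of $h_s^+$ correspond to the transverse invariant measures of $\F$.
\end{enumerate}
\end{theorem}

Both bounds are optimal: the conclusion of (i) fails for a foliation with $\kappa=1$, and that of (ii) fails for foliations with arbitrarily small $\kappa>0$. The next statement contains the theorem of \cite{ADMV}, which our proof does not use.

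\begin{corollary}\label{cor}
Let $\F$ be minimal, with a unique transverse invariant measure. If $\kappa=0$, then $h_s^+$ is strictly ergodic. This is the case whenever $\F$ is transversely conformal, in particular when it is Riemannian or of codimension one.
\end{corollary}

Without a further hypothesis, the answer to the question is negative.

\begin{theorem}\label{thm:counter}
For every $m\geq3$ there is a $C^\infty$ minimal foliation by hyperbolic surfaces, of codimension $m$ on a closed manifold, which has exactly one transverse invariant measure up to scale, and whose horocycle flow is minimal but not uniquely ergodic.
\end{theorem}

We do not settle the question for foliations of codimension two that are not transversely conformal.

Theorem~\ref{thm:rigidity} comes from two estimates for the volume of the set of points whose horocycle looks $\nu$-generic up to length $e^T$. If $\nu$ is not invariant under the geodesic flow, Ratner's shearing argument \cite{Ratner92} bounds this volume by $Ce^{-T}$. Thickening a generic horocycle, in the spirit of \cite{Coudene}, bounds it below by roughly $e^{-\kappa T}$. Geodesics in nearby leaves are compared only during a finite time.

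For Theorem~\ref{thm:counter} we build a foliation that carries, besides its transverse invariant measure, a harmonic measure which is not completely invariant. Minimal foliations with several harmonic measures were constructed by Deroin \cite{Deroin}, following Petite. Our main ingredient is a minimal flow on $\T^3$ with several asymptotic cycles, obtained by the method of Anosov--Katok \cite{AK} and Fathi--Herman \cite{FH}. It is inspired by Avila's unpublished minimal diffeomorphism of $\T^2$ whose rotation set is a segment (see \cite{KPS}).

Section~\ref{s:prel} fixes the notation and proves a large deviation estimate. Section~\ref{s:ex} illustrates Theorem~\ref{thm:rigidity} and shows that it is sharp. Sections~\ref{s:rig} and~\ref{s:counter} contain the proofs of the two theorems.

\section{Preliminaries and notation}\label{s:prel}

\subsection{The foliated flows}
Foliations are $C^\infty$, with oriented leaves and a smooth leafwise conformal structure. Each leaf is uniformised by the disc and carries its Poincar\'e metric. We let $G$ act on the left, with
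\[
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
v_r=\begin{pmatrix}1&0\\r&1\end{pmatrix}
\]
acting as $g_{-t}$, $h^+_{-s}$ and $h^-_{-r}$. These form the groups $A$, $U^+$ and $U^-$. We have $a_tu_s=u_{e^ts}a_t$ and $a_tv_r=v_{e^{-t}r}a_t$. Put $B^\pm=AU^\pm$, and let $\M^\pm$ be the compact set of $B^\pm$-invariant probability measures. The group $U^+$ acts freely: from one periodic orbit, $a_{-t}$ would produce arbitrarily short ones.

Fix a smooth Riemannian metric on $\hat M$, with distance $d$. The conformal factor of the Poincar\'e metric is continuous together with all its leafwise derivatives \cite{Candel}, and it is H\"older continuous on $M$ \cite[Theorem 2.1]{DNS}. By interpolation, its leafwise gradient is also H\"older. The vector fields generating the action are therefore H\"older, and uniformly Lipschitz along leaves. Gronwall's lemma gives $\alpha>0$ such that $d(gx,gy)\leq Cd(x,y)^\alpha$ for $g$ in a compact subset of $G$.

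A probability measure on $M$ is \emph{harmonic} if it annihilates leafwise Laplacians. Equivalently, in each foliated chart it is the integral, against a transverse measure, of the areas of the plaques weighted by positive harmonic functions \cite{Garnett}. It is \emph{completely invariant} if these functions are constant, that is, if it comes from a transverse invariant measure. This happens exactly when it annihilates the divergence of every smooth leafwise vector field. Projection to $M$ identifies $\M^+$ with the harmonic measures \cite{BM}, and the $G$-invariant probability measures with the completely invariant ones \cite[Theorem 5.2]{CM}.

\subsection{Holonomy and volume}
Let $\Tr_x(r)$ be the exponential image of the closed $r$-ball in the normal space to the $G$-orbit at $x$. Let $g$ be $a_t$ or $u_t$ with $|t|\leq2$, and let $y\in\Tr_x(r)$ with $r$ small. Denote by $y'\in\Tr_{gx}(Cr)$ the image of $y$ under the holonomy along the flow segment from $x$ to $gx$. The points $gy$ and $y'$ lie in one plaque, so the H\"older estimate gives
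\begin{equation}\label{eq:hol}
gy=c\,y',\qquad c\in G,\qquad d_G(c,1)\leq C\,d(x,y)^\alpha ,
\end{equation}
where $d_G$ is a left-invariant Riemannian distance. The holonomy maps are smooth, with uniform bounds.

Let $D_t(x)$ be the linear holonomy from $x$ to $a_tx$, and $J_t=|\det D_t|$. Let $\omega$ be the measure on $\hat M$ given by the Haar measure along $G$-orbits times the transverse Riemannian volume. Since $G$ is unimodular, $\omega(a_tE)=\int_EJ_t\,d\omega$. Likewise $v_r$ has bounded Jacobian for $|r|\leq1$, so Fubini's theorem gives
\begin{equation}\label{eq:fubini}
\omega(E)\leq C\sup_x\,\Leb\{r\in[0,1]:v_rx\in E\}
\end{equation}
for every Borel set $E$.

\subsection{Large deviations}
The following is a version of the martingale argument of Chaika and Eskin \cite{CE}; see also \cite{AAEKMU}.

\begin{lemma}\label{l:ld}
Let $\psi\in C(\hat M)$ satisfy $\int\psi\,d\mu\leq0$ for all $\mu\in\M^+$, and let $\eps>0$. There are $C,c>0$ such that, for all $x$ and $T\geq1$,
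\[
\Leb\Big\{s\in[0,1]:\frac1T\int_0^T\psi(a_tu_sx)\,dt>\eps\Big\}\leq Ce^{-cT}.
\]
The same holds with $\M^-,a_{-t},v_s$ in place of $\M^+,a_t,u_s$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, $\psi-\eps/2$ is bounded above by a finite sum of functions $f\circ g-f$, with $f$ continuous and $g\in A\cup U^+$. The terms with $g\in A$ have bounded integrals along $A$-orbits. So we may assume that $\psi=f\circ u_\rho-f$.

Fix an integer $n$. Put $L=2\log n$ and $t_j=t_0+jL$, where $t_0\in[\log n,3\log n)$, and let
\[
\xi_j(s)=\psi(a_{t_j}u_sx)=\psi(u_{se^{t_j}}a_{t_j}x).
\]
The partitions $P_j$ of $\R$ by the points of $ne^{-t_j}\Z$ are nested. The mean of $\xi_j$ on an atom of $P_j$ is $O(1/n)$. Its oscillation on an atom of $P_{j+1}$ tends to $0$ uniformly as $n\to\infty$. Hence $\xi_j$ is within some $\delta_n\to0$ of the martingale difference $\mathbb E(\xi_j|P_{j+1})-\mathbb E(\xi_j|P_j)$, which is bounded by $2\|\psi\|_\infty$. For $b>0$, the Azuma--Hoeffding inequality gives
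\[
\int_0^1\exp\Big(b\sum_{j<k}\xi_j(s)\Big)ds\leq2\exp\big(kb\,(\delta_n+2b\|\psi\|_\infty^2)\big).
\]
By Jensen's inequality we may replace the sum by its mean over $t_0$, which is $L^{-1}\int_{\log n}^{\log n+kL}\psi(a_tu_sx)\,dt$. Choose $n$ and $b$ with $\delta_n+2b\|\psi\|^2_\infty<\eps/2$ and apply Markov's inequality. The second statement is symmetric.
\end{proof}

\section{Two examples}\label{s:ex}

\subsection{An example}
Let $\F$ be the suspension of an action of the fundamental group of a closed hyperbolic surface $S$ by diffeomorphisms of a closed manifold.

Suppose first that the action factors through an abelian group; it may contain Anosov diffeomorphisms. Then $\log\|D_t^{\pm1}\|\leq C(1+|w_t|)$, where $w_t\in H_1(S,\R)$ is the displacement of the geodesic. Every $\mu\in\M^+$ projects to the Liouville measure of $S$, for which $w_t/t\to0$ almost surely. So $\kappa=0$, and the invariant measures of $h^+_s$ correspond exactly to those of the action.

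Suppose instead that the generators are $C^1$-close to isometries. Then $\|D_t^{\pm1}\|\leq Ce^{\eps t}$ with $\eps$ small, so $\kappa\leq2m\eps$ and Theorem~\ref{thm:rigidity}(i) applies. Among such actions are non-elementary projective actions on the circle, which preserve no measure. Thus (ii) fails for arbitrarily small $\kappa$.

\subsection{A non-example}\label{ss:sol}
Take a matrix in $SL(2,\Z)$ with eigenvalues $e^{\pm\ell}$, $\ell>0$, and eigencoordinates $(z_1,z_2)$ on $\T^2$. Let
\[
Z=(\R\times\T^2)\big/\,(x,z_1,z_2)\sim(x+1,e^{-\ell}z_1,e^{\ell}z_2).
\]
The foliation $dz_2=0$, also discussed in \cite{ADMV}, has the hyperbolic metric $\ell^2dx^2+e^{2\ell x}dz_1^2$ and the transverse metric $e^{-2\ell x}dz_2^2$. We have $\|D_t\|\asymp e^{-t}$ along every ray that does not head to $x=-\infty$, hence at all but at most one point of each $U^+$-orbit. So $\lambda=0$, $\sigma=-1$ and $\kappa=1$.

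The vectors whose $a_t$-orbit comes from $x=-\infty$ form a copy of $Z$. On it, $U^+$ preserves each torus $\{x=\text{const}\}$, while $A$ moves these tori. Thus (i) fails for $\kappa=1$.

\section{Foliations with small transverse exponents}\label{s:rig}

Throughout this section $\eps>0$ is fixed and $T$ is a large integer. Constants may depend on $\eps$ but not on $T$.

\subsection{Following geodesics in nearby leaves}
The continuous functions $\mu\mapsto2^{-k}\int\log^+\|D_{2^k}\|\,d\mu$ on $\M^+$ decrease to limits at most $\lambda$. By compactness, there is $L$ such that $\int\log^+\|D_L\|\,d\mu\leq(\lambda+\eps)L$ for all $\mu\in\M^+$. Let $E_T$ be the closed set of points $z$ such that
\[
\frac1T\int_0^T\log^+\|D_L(a_tz)\|\,dt\leq(\lambda+2\eps)L
\qquad\text{and}\qquad \log J_T(z)\geq(\sigma-\eps)T .
\]
Note that $\log J_T(z)=\int_0^T\log J_1(a_tz)\,dt+O(1)$. By Lemma~\ref{l:ld} and Fubini's theorem,
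\begin{equation}\label{eq:ET}
\nu(E_T)\to1,\quad\text{uniformly over all $U^+$-invariant probability measures $\nu$.}
\end{equation}

\begin{definition}
A point $w$ \emph{$\delta$-follows} $z$ if $d(a_tw,a_tz)\leq\delta$ for $0\leq t\leq T$.
\end{definition}

Put $r_T=e^{-(\lambda+4\eps)T}$, and let $B^-(\delta')$ be the closed $\delta'$-ball about $1$ in $B^-$.

\begin{lemma}\label{l:shadow}
For every $\delta>0$ there is $\delta'>0$ such that the following holds for large $T$. Let $y\in Q_z:=B^-(\delta')\Tr_z(r_T)$, and let $s\in[0,2]$ satisfy $u_sz\in E_T$. Then $[s-\delta,s+\delta]$ contains an interval of length $\delta'e^{-T}$ of values $s'$ for which $u_{s'}y$ $\delta$-follows $u_sz$.
\end{lemma}

\begin{proof}
Assume first that $y\in\Tr_z(r_T)$, and put $z'=u_sz$. By averaging, there is $t_0\in[0,L)$ with
\[
\sum_{j\geq0,\ t_0+jL\leq T}\log^+\|D_L(a_{t_0+jL}z')\|\leq(\lambda+2\eps)T.
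\]
On sufficiently small discs, the holonomy from $x$ to $a_Lx$ multiplies the distance to the centre by at most $e^{\eps L}\max(1,\|D_L(x)\|)$. By induction, the holonomy images $y_n$ of $y$ at the points $a_nz'$, $0\leq n\leq T$, are defined and lie in $\Tr_{a_nz'}(Ce^{-\eps T})$. By \eqref{eq:hol},
\[
u_sy=c_0y_0,\qquad a_1y_{n-1}=c_ny_n,\qquad d_G(c_n,1)\leq Ce^{-\alpha\eps T}.
\]

Near the identity, $G=B^-U^+$. Set $s_T=0$, and define $q_n\in B^-$ and $s_{n-1}\in\R$ by descending induction through
\[
u_{s_n}c_n^{-1}=q_n^{-1}u_{e s_{n-1}}\quad(n\geq1),\qquad u_{s_0}c_0^{-1}=q_0^{-1}u_{s_{-1}}.
\]
Since $e|s_{n-1}|\leq|s_n|+Ce^{-\alpha\eps T}$ for $n\geq1$, all the numbers $s_n$ and $d_G(q_n,1)$ are $O(e^{-\alpha\eps T})$. With $s'=s+s_{-1}$ we get
\[
a_nu_{s'}y=p_nu_{s_n}y_n,\qquad p_0=q_0,\qquad p_n=(a_1p_{n-1}a_{-1})\,q_n .
\]
Conjugation by $a_t$, $t\geq0$, does not expand the Lie algebra of $B^-$, so $d_G(p_n,1)=O(Te^{-\alpha\eps T})$. Hence $u_{s'}y$ $o(1)$-follows $z'$.

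Now let $p\in B^-(\delta')$. We can write $u_{s''}p=p'u_{s'}$, where $p'\in B^-$, and both $d_G(p',1)$ and $|s''-s'|$ are $O(\delta')$. If $|\tau|\leq\delta'e^{-T}$ and $0\leq t\leq T$, then $a_tu_\tau p'a_{-t}$ is $O(\delta')$-close to $1$. So $u_{s''+\tau}py$ $\delta$-follows $z'$ when $\delta'$ is small.
\end{proof}

The correspondence $s\mapsto s'$ almost preserves lengths at all scales above $e^{-T}$.

\begin{lemma}\label{l:match}
For every $\gamma>0$ there is $\delta>0$, independent of $T$, with the following property. If $w$ $\delta$-follows $z$, and $u_{s'}w$ $\delta$-follows $u_sz$ with $|s|,|s'|\leq4$, then $|s'-s|\leq\gamma(|s|+e^{-T})$.
\end{lemma}

\begin{proof}
Take the largest $t\in[0,T]$ with $e^t\max(|s|,|s'|)\leq4$. The points $a_tw$ and $a_tz$ are $\delta$-close, and so are their images under $u_{e^ts'}$ and $u_{e^ts}$ respectively. As $U^+$ acts freely on a compact space, $e^t|s'-s|$ tends to $0$ uniformly with $\delta$. Finally, $e^{-t}\leq|s|+|s'-s|+e^{-T}$.
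\end{proof}

\begin{proposition}\label{p:thick}
Let $c_0>0$, and let $\delta$ be small enough. Suppose that $I\subset[0,1]$ is compact, $\Leb(I)\geq c_0$, and $u_sz\in E_T$ for all $s\in I$. Let $W$ be the set of points $u_{s'}y$, with $y\in Q_z$, which $\delta$-follow $u_sz$ for some $s\in I$ with $|s-s'|\leq\delta$. Then, for large $T$,
\[
\omega(a_TW)\geq c\,e^{-(\kappa+(4m+2)\eps)T},
\]
where $c>0$ does not depend on $T$, $z$ or $I$.
\end{proposition}

\begin{proof}
The set $W$ is compact. Choose an $e^{-T}$-separated subset of $I$ with at least $c_0e^T/2$ points. For each $y\in Q_z$, Lemma~\ref{l:shadow} attaches an interval to each of these points. The intervals are disjoint, by Lemma~\ref{l:match} with $\gamma=1/4$. So $\Leb\{s'\in[-1,2]:u_{s'}y\in W\}\geq c_0\delta'/2$.

The map $(s',p,y)\mapsto u_{s'}py$ on $[-1,2]\times B^-(\delta')\times\Tr_z(r_T)$ has bounded multiplicity, and it pulls $\omega$ back to a measure uniformly comparable with the product measure. Hence $\omega(W)\geq c\,r_T^m$. For small $\delta$, uniform continuity of $\log J_1$ gives $J_T\geq e^{(\sigma-2\eps)T}$ on $W$. Multiplying these two bounds proves the proposition.
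\end{proof}

\subsection{Shearing}\label{ss:shear}
Suppose that $\nu$ is $U^+$-ergodic and not $A$-invariant. Choose $\tau>0$ and a continuous function $f:\hat M\to[0,1]$ with $\Delta=|\nu(f\circ a_\tau)-\nu(f)|>0$. Let $\Omega(S_0,S_1,\gamma)$ be the set of points $x$ such that
\[
\Big|\frac1S\int_0^S\phi(u_sx)\,ds-\nu(\phi)\Big|\leq\gamma
\quad\text{for all }S\in[S_0,S_1]\text{ and }\phi\in\{f,f\circ a_\tau\}.
\]

\begin{lemma}\label{l:shear}
There is $\gamma\in(0,1/3)$ such that $\omega\big(\Omega(S_0,S_1,7\gamma)\big)\leq C(S_0)/S_1$ whenever $S_1\geq S_0\geq1$.
\end{lemma}

\begin{proof}
We use the identity
\[
u_sv_r=v_{r/(1+rs)}\,a_{2\log(1+rs)}\,u_{s/(1+rs)}.
\]
Put $k_1=e^{\tau/2}-1$, fix $k_2>k_1$ close to $k_1$, and put $k_i'=k_i/(1+k_i)$. For $s\in[k_1/r,k_2/r]$, the middle factor is close to $a_\tau$ and the derivative of $s/(1+rs)$ is almost constant. So, for all small $r>0$, the mean of $f(u_sv_rx)$ over $[k_1/r,k_2/r]$ is within $\Delta/3$ of the mean of $f(a_\tau u_sx)$ over $[k'_1/r,k'_2/r]$.

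Suppose that $x$ and $v_rx$ both belong to $\Omega=\Omega(S_0,S_1,7\gamma)$ and that $k/S_1\leq r\leq1/(kS_0)$, where $k$ is a large constant. Then the two means are within $O(\gamma)$ of $\nu(f)$ and $\nu(f\circ a_\tau)$ respectively. This is impossible for small $\gamma$. Therefore $\Omega$ meets each $U^-$-segment of length $1/(kS_0)$ in a set of length at most $k/S_1$. Now apply \eqref{eq:fubini}.
\end{proof}

\subsection{Invariant measures of the horocycle flow}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
By ergodic decomposition we may assume that $\nu$ is $U^+$-ergodic.

(i) Suppose that $\nu$ is not $A$-invariant, and keep the notation of \S\ref{ss:shear}. By Birkhoff's theorem, there is $S_0\geq3/\gamma$ such that $\Omega_\infty=\Omega(S_0,\infty,\gamma)$ has $\nu$-measure greater than $3/4$. Let $K_T$ be the set of $z\in E_T\cap a_{-T}\Omega_\infty$ such that
\[
\Leb\{s\in[0,S]:u_sz\notin E_T\}\leq\gamma S\quad\text{for all }S>0.
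\]
The measure $(a_{-T})_*\nu$ is $U^+$-invariant. By \eqref{eq:ET} and the maximal ergodic theorem, it gives $K_T$ mass greater than $1/2$ for large $T$. So there are $z$ and a compact set $I\subset[0,1]$, with $\Leb(I)\geq1/2$, such that $u_sz\in K_T$ for $s\in I$. Form the set $W$ of Proposition~\ref{p:thick}. We claim that, for small $\delta$,
\begin{equation}\label{eq:incl}
a_TW\subset\Omega(S_0,e^T,7\gamma).
\end{equation}

Let $w\in W$ $\delta$-follow $u_{s_0}z$ as in the definition of $W$. Put $x'=a_Tw$ and $x=a_Tu_{s_0}z$. The closed set $H=\{\rho\in[0,e^T]:u_\rho x\in a_TE_T\}$ contains $0$ and has density at least $1-\gamma$ in each $[0,S]$, $S\leq e^T$. Lemmas~\ref{l:shadow} and~\ref{l:match}, rescaled by $e^T$, give a map $\rho\mapsto\rho'$ on $H$ such that $0'=0$ and
\[
d(u_{\rho'}x',u_\rho x)\leq\delta,\qquad
|(\rho'_2-\rho'_1)-(\rho_2-\rho_1)|\leq\gamma(|\rho_2-\rho_1|+1).
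\]
Fix $S\in[S_0,e^T]$. Put $\rho_1=0$, and let $\rho_{j+1}$ be the least element of $H\cap[\rho_j+1,S]$, as long as there is one. There are at most $S+1$ intervals $[\rho_j,\rho_j+1)$, and they cover $H\cap[0,S]$. The intervals $[\rho'_j,\rho'_j+1-2\gamma)$ are disjoint and lie in $[0,(1+\gamma)(S+1)]$.

Let $\phi$ be one of $f$, $1-f$, $f\circ a_\tau$, $1-f\circ a_\tau$. For small $\delta$ we have $|\phi(u_{\rho_j'+t}x')-\phi(u_{\rho_j+t}x)|\leq\gamma$ for all $t\in[0,1]$. Summing over $j$ gives
\[
\int_0^S\phi(u_sx')\,ds\geq\int_0^S\phi(u_sx)\,ds-5\gamma S-3\geq(\nu(\phi)-7\gamma)S .
\]
The four choices of $\phi$ yield \eqref{eq:incl}.

Proposition~\ref{p:thick} and Lemma~\ref{l:shear} now give $c\,e^{-(\kappa+(4m+2)\eps)T}\leq Ce^{-T}$ for all large $T$. As $\eps$ is arbitrary, $\kappa\geq1$. This proves (i).

(ii) By (i), $\nu\in\M^+$. Suppose that $\nu$ is not $U^-$-invariant. Then some continuous function $\psi=f\circ v_\rho-f$ has $\nu(\psi)=3$. By Lemma~\ref{l:ld} and \eqref{eq:fubini}, the set
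\[
N_T=\Big\{x:\frac1T\int_0^T\psi(a_{-t}x)\,dt>1\Big\}
\]
satisfies $\omega(N_T)\leq Ce^{-c_1T}$, where $c_1>0$ depends only on $\psi$. Choose $\eps$ with $(4m+2)\eps<c_1$.

The function $T^{-1}\int_0^T\psi(a_tz)\,dt$ is bounded by $\|\psi\|_\infty$ and has $\nu$-mean $3$. So, for large $T$, it is at least $2$ on a subset of $E_T$ whose $\nu$-measure is bounded away from $0$. Choose $z$ and $I$ as before, using this subset in place of $K_T$. For small $\delta$ we have $a_TW\subset N_T$. Since $\kappa=0$, this contradicts Proposition~\ref{p:thick}. Thus $\nu$ is invariant under $U^+$ and $U^-$, which generate $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If $\kappa=0$, then $h_s^+$ has a unique invariant probability measure. This measure has full support because $\F$ is minimal, so the flow is strictly ergodic.

Let $\F$ be transversely conformal. We use the contraction argument familiar from \cite{DK}. The cocycle $\|D_t\|$ is multiplicative and all the exponents at a point coincide. If $\kappa\neq0$, Birkhoff's theorem gives a point $x$ at which $\|D_t(x)\|$ decays exponentially, either as $t\to+\infty$ or as $t\to-\infty$. By uniform continuity of the derivative of the holonomy, a small disc $\Tr_x(r)$ then has holonomy images whose diameters tend to $0$. Since $\F$ is minimal, the transverse invariant measure is positive on this disc and has no atoms, so it is uniformly small on small discs. This contradicts its invariance.
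\end{proof}

\section{Foliations whose horocycle flow is not uniquely ergodic}\label{s:counter}

\subsection{A flow on the three-torus}
Let $\ell$ be as in \S\ref{ss:sol}, and let $\eta$ be $\ell$ times the differential of the first standard coordinate of $\T^3$. For a smooth vector field $Y$ on $\T^3$, with flow $\varphi_t$, put
\[
\phi=\eta(Y),\qquad \beta_t=\int_0^t\phi\circ\varphi_s\,ds,\qquad R_Y=\int_0^\infty e^{-\beta_t}\,dt\in(0,\infty].
\]
Call a probability measure $\varrho$ \emph{conformal} if $\int(YF+\phi F)\,d\varrho=0$ for all smooth $F$.

\begin{proposition}\label{p:flow}
There is a smooth vector field $Y$ on $\T^3$ whose flow is minimal, has exactly one conformal measure, and has an invariant probability measure $\mu_1$ with $\int R_Y\,d\mu_1\leq1$.
\end{proposition}

We obtain $Y$ as a limit of integrable fields.

\begin{definition}
A field $Y$ is a \emph{model} if there are global smooth coordinates $(x,y,\theta)\in\T^3$ in which $\eta=\ell\,dx+dK$ for a smooth function $K$, $Y=p(\theta)\partial_x+q(\theta)\partial_y$, and:
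\begin{enumerate}
\item[(a)] $p\geq0$, $q>0$, and on some interval $p=0$ and $q$ is constant;
\item[(b)] for some $\theta_1$, we have $p(\theta_1)>0$ and $\int R_Y(x,y,\theta_1)\,dx\,dy<1$.
\end{enumerate}
\end{definition}

Models exist: use the standard coordinates and take $\ell p(\theta_1)>1$. For a model, $\varrho$ is conformal if and only if $e^{-K}\varrho$ annihilates all functions $YF+\ell pF$. Taking $F=1$ shows that $e^{-K}\varrho$ is then carried by $\{p=0\}$, and hence invariant. So the conformal measures of a model are the mixtures of the normalised measures $e^{\beta_t}dt$ on the periodic orbits in $\{p=0\}$.

\begin{lemma}\label{l:perturb}
Let $Y$ be a model, $F\in C(\T^3)$ and $\delta>0$. There are models $Y'$, arbitrarily $C^\infty$-close to $Y$, such that every orbit of $Y'$ meets every open ball of radius $\delta$, and the integrals of $F$ against any two conformal measures of $Y'$ differ by less than $\delta$.
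\end{lemma}

\begin{proof}
\emph{Step 1: changing $p$.} Inside the interval in (a), choose two short adjacent closed intervals, $I_1$ followed by $I_2$, and an interval $I_3$ in the interior of $I_2$. Choose a finite set $\Theta\ni\theta_1$, disjoint from $I_1\cup I_2$, such that the tori over $\Theta$ are together $\delta/2$-dense. Replace $p$ by a $C^\infty$-close function $\tilde p$ such that
\[
\tilde p>0\text{ off }I_1\cup I_2,\qquad \tilde p=0\text{ on }I_1,\qquad \tilde p\leq0\text{ on }I_2,\qquad \tilde p=-q/n\text{ on }I_3,
\]
where $n$ is a large integer, and such that $\tilde p/q$ is irrational on $\Theta$. The field $\tilde Y=\tilde p\,\partial_x+q\,\partial_y$ still satisfies (b), because on that torus $\beta_t=\ell\tilde p(\theta_1)t+K\circ\varphi_t-K$.

\emph{Step 2: a shear.} Fix $\theta_*$ in the interior of $I_1$. For a smooth real function $\chi$ supported in $I_1$ and for $x_*\in\T$, let $\pi_{x_*}$ be the image of the measure $e^{\ell\chi(\theta)}dy\,d\theta$ on $\T\times I_1$ under the map $(y,\theta)\mapsto(x_*+\chi(\theta),y,\theta)$. We can choose $\chi$ so that $\pi_{x_*}$ has arbitrarily large mass and, once normalised, is weakly as close as we wish to $dx\,dy$ on $\{\theta=\theta_*\}$, uniformly in $x_*$.

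Indeed, the function $\chi_0(t)=-\ell^{-1}\log(1-(1-e^{-\ell})t)$ sends the measure $e^{\ell\chi_0}dt$ on $[0,1]$ to a multiple of Lebesgue measure on $[0,1]$. Take $\chi=h+\chi_0((\theta-\theta_*)/w)$ on $[\theta_*,\theta_*+w]$, with $w$ small and then $h$ large. Cut it off in much thinner margins, keeping $\chi\leq h+2$. The precision required depends only on $F$, $K$ and $\delta$; it is used in Step 6.

We now work in the coordinates $(\tilde x,y,\theta)$, where $\tilde x=x-\chi(\theta)$. They leave the expression of $\tilde Y$ unchanged.

\emph{Step 3: a slow drift in $\theta$.} Put $\xi=n\tilde x+y$. Take smooth functions $\zeta_1,\zeta_2,\zeta_3:\T\to[0,1]$ as follows. The function $\zeta_1$ is supported near $\theta_1$, where $\tilde p>0$, and equals $1$ only at $\theta_1$. The function $\zeta_2$ is supported in $I_3$ and attains the value $1$. The function $\zeta_3$ equals $1$ on an interval and vanishes somewhere. For $\eps>0$ and $s_1,s_2\in[0,1)$, set
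\[
Y'=\tilde Y+E\,\partial_\theta,\qquad E=\eps\big(1-s_1\zeta_1(\theta)-s_2\zeta_2(\theta)\zeta_3(\xi)\big)>0.
\]
As $\eps\to0$, $Y'$ tends to $\tilde Y$ in $C^\infty$, uniformly in $s_1$ and $s_2$. Every orbit of $Y'$ crosses each torus over $\Theta$, and for small $\eps$ it then stays close to a long, nearly dense orbit segment of $\tilde Y$ in that torus. This gives the required density. We fix $\eps$, small enough also for Step 6, and choose $s_1$ and $s_2$ afterwards.

\emph{Step 4: condition (a).} The function $(n\tilde p+q)/E$ vanishes over $I_3$, so it depends only on $\theta$, and not on $s_2$. Its integral over $\T$ tends continuously to $+\infty$ as $s_1\to1$. We take $s_1$ in a sequence tending to $1$ along which this integral is an integer. For $\theta_3\in I_3$, the formula
\[
\theta'=\xi-\int_{\theta_3}^\theta\frac{n\tilde p+q}{E}\,d\theta
\]
then defines a circle-valued first integral of $Y'$, equal to $\xi$ over $I_3$. So $E$ is a function of $(\theta,\theta')$. Integrating with $\theta'$ fixed, put
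\begin{gather*}
\tau(\theta')=\int_\T\frac{d\theta}E,\qquad P(\theta')=\int_\T\frac{\tilde p\,d\theta}E,\\
y'=\frac1\tau\int_{\theta_3}^\theta\frac{d\theta}E,\qquad
x'=\tilde x-\int_{\theta_3}^\theta\frac{\tilde p\,d\theta}E+Py'.
\end{gather*}
Then $(x',y',\theta')$ are global coordinates, $x'-x$ is a real-valued function on $\T^3$, and $Y'=(P/\tau)\partial_{x'}+(1/\tau)\partial_{y'}$.

Where $\zeta_3(\theta')=0$, the function $P$ takes a value independent of $s_2$, which is positive for $s_1$ near $1$. Moreover $P$ decreases with $s_2\zeta_3(\theta')$, and tends to $-\infty$ as this product tends to $1$. Choose $s_2$ so that $P=0$ where $\zeta_3=1$. Then $P\geq0$, and (a) holds.

\emph{Step 5: condition (b).} Take a torus $\{\theta'=\theta'_1\}$ with $\zeta_3(\theta_1')=0$. On it, $Y'$ agrees with $Y_{s_1}=\tilde Y+\eps(1-s_1\zeta_1)\partial_\theta$. The invariant measure $dx'dy'$ of this torus has $\theta$-marginal proportional to $d\theta/(1-s_1\zeta_1)$. As $s_1\to1$, any limit of these measures is therefore a $\tilde Y$-invariant measure on $\{\theta=\theta_1\}$. By irrationality, it is $dx\,dy$.

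In each turn of $\theta$, an orbit of $Y_{s_1}$ spends time at most $1/\eps$ outside the support of $\zeta_1$. It spends a time tending to infinity inside, where $\tilde p$ is bounded below. So $\beta_t\geq ct-C$ for $t\geq0$, with $c>0$ and $C$ independent of $s_1$ near $1$. Hence $R_{Y_{s_1}}$ converges uniformly to the continuous function $R_{Y_1}$, which equals $R_{\tilde Y}$ on $\{\theta=\theta_1\}$. Thus (b) holds for $s_1$ close to $1$, and $Y'$ is a model.

\emph{Step 6: conformal measures.} Consider an orbit with $P=0$. It closes up after one turn of $\theta$. A real lift of $\tilde x$ is periodic along it and, by the signs of $\tilde p$, takes its maximum $x_*$ over $I_1$. The conformal measure on this orbit is proportional to
\[
\eps\,e^{\ell(\tilde x-x_*)+\ell\chi+K}\,dt .
\]
Over $I_1$ we have $\tilde x=x_*$, $\dot\theta=\eps$, and $\dot y=q$ is constant. So this part of the measure approaches $e^K\pi_{x_*}$ as $\eps\to0$, uniformly over all such orbits and all $s_1,s_2$.

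The rest has mass at most $(1+O(\eps))\max e^K$, again uniformly. Indeed, $\chi=0$ there, and $\eps\,dt=d\theta$ outside $I_3$ and the support of $\zeta_1$. On each of these two sets $|\tilde p|$ is bounded below, so $\int e^{\ell(\tilde x-x_*)}dt=O(1)$.

By the choice of $\chi$, for small $\eps$ the integral of $F$ against every conformal measure of $Y'$ is within $\delta/3$ of its mean against $e^Kdx\,dy$ on $\{\theta=\theta_*\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:flow}]
Let $\mathcal Y$ be the $C^\infty$-closure of the set of models; it is a Baire space. Taking weak limits, every $Y\in\mathcal Y$ has a conformal measure. It also has an invariant probability measure $\mu_1$ with $\int\!\int_0^Te^{-\beta_t}dt\,d\mu_1\leq1$ for all $T$, and so $\int R_Y\,d\mu_1\leq1$.

For fixed $F$ and $\delta$, the two properties in Lemma~\ref{l:perturb} are open in $\mathcal Y$. For the first this follows from compactness of $\T^3$, and for the second from the fact that limits of conformal measures are conformal. By the lemma, the set where both hold is dense. Intersect these sets over $\delta=1/k$, $k\geq1$, and over a countable dense set of functions $F$.
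\end{proof}

\subsection{A foliation with two harmonic measures}
Let $M_0=Z\times\T^2$, with $Z$ as in \S\ref{ss:sol}. It is a flat torus bundle over $\T^3$, with fibre coordinates $(z_1,z_2)$ and $\eta=\ell\,dx$. Lift horizontally the field $Y$ of Proposition~\ref{p:flow}. The vector fields
\[
V_1=e^{-\ell x}\partial_{z_1},\qquad V_2=Y+e^{\ell x}\partial_{z_2}
\]
are well defined on $M_0$, and $[V_2,V_1]=-\phi V_1$. They span an oriented foliation $\F_0$ of codimension three. Declare them orthonormal. Along the leaves we then have
\[
\operatorname{div}V_1=0,\qquad\operatorname{div}V_2=\phi,\qquad\Delta_{\F_0}=V_1^2+V_2^2+\phi V_2 .
\]

\begin{proposition}\label{p:F0}
The foliation $\F_0$ is minimal and has exactly one transverse invariant measure up to scale. It also has a harmonic measure that is not completely invariant.
\end{proposition}

\begin{proof}
On each fibre, $V_1$ generates an irrational linear flow. Since $Y$ is minimal, so is $\F_0$.

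A probability measure is completely invariant if and only if it annihilates all functions $V_1F$ and $V_2F+\phi F$. The first condition says that it is the Haar measure on the fibres, over some measure $\varrho$ on $\T^3$. Averaging over the fibres kills $V_1$ and turns $V_2$ into $Y$. So the second condition says that $\varrho$ is conformal, and there is exactly one solution.

We now use the classical stationary density of a one-dimensional diffusion with positive speed. The function $R_T=\int_0^Te^{-\beta_t}dt$ satisfies $\phi R_T-YR_T=1-e^{-\beta_T}$. As $\mu_1$ is invariant, every smooth $F$ on $\T^3$ satisfies
\[
\int(YF+\phi F)R_T\,d\mu_1=\int F(1-e^{-\beta_T})\,d\mu_1 .
\]
Since $R_Y$ is integrable, $\int e^{-\beta_T}d\mu_1\to0$ along a sequence $T\to\infty$. Therefore $\int(YF+\phi F)R_Y\,d\mu_1=\int F\,d\mu_1$. Taking $F=1$ shows that the normalisation of $R_Y\mu_1$ is not conformal. Replacing $F$ by $YF$ shows that it annihilates $Y^2F+\phi YF$. Its lift to $M_0$ by the Haar measure of the fibres is thus harmonic and not completely invariant.
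\end{proof}

\subsection{Making the leaves hyperbolic}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
The zero section $\{z_1=z_2=0\}\simeq\T^3$ is transverse to $\F_0$. Parametrise a neighbourhood of it by $(b,t,s)\mapsto\exp(tV_2)\exp(sV_1)b$, with $b\in\T^3$. The leafwise metric becomes $dt^2+e^{2\beta_t(b)}ds^2$, so $\int_0^te^{-\beta_{t'}(b)}dt'+is$ is a conformal coordinate on the plaques. We obtain a neighbourhood $\T^3\times\mathbb D$, where $\mathbb D$ is a closed disc and the plaques $\{b\}\times\mathbb D$ carry their standard conformal structure.

Let $\Sigma\to\mathbb D$ be the double cover branched at four interior points. The surface $\Sigma$ has genus one, and the cover is trivial over $\partial\mathbb D$. Glue $\T^3\times\Sigma$ to two copies of $M_0\setminus(\T^3\times\operatorname{int}\mathbb D)$. This gives a closed $5$-manifold $M_1$ with a smooth foliation $\F_1$, a smooth leafwise conformal structure, and a branched cover $M_1\to M_0$ that is conformal on leaves.

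A component $T_1$ of the ramification locus maps diffeomorphically onto a transversal $T_0$ of $\F_0$, and it is the whole preimage of $T_0$. Leafwise paths can be lifted and projected. So $T_1$ meets every leaf of $\F_1$, and the holonomy pseudogroups on $T_0$ and $T_1$ coincide. Hence $\F_1$ is minimal and has a unique transverse invariant measure. Each leaf is noncompact and contains a copy of $\Sigma$, so it is uniformised by the disc.

Harmonicity of functions is conformally invariant. Pull back the local harmonic densities of the measure in Proposition~\ref{p:F0}, and integrate them against the Poincar\'e area and the same local transverse measures. After normalisation, this gives a harmonic measure for $\F_1$ that is not completely invariant.

For $m=3$, take $\F=\F_1$. For $m=3+k$, choose a non-separating simple closed curve $\Gamma\subset\Sigma$ and a closed $1$-form $\varpi$, supported near $\Gamma$, whose periods are the intersection numbers with $\Gamma$. Pull $\varpi$ back to $\T^3\times\Sigma$ and extend it by zero to $M_1$. Choose $e\in\R^k$ generating a dense subgroup of $\T^k$. Let $\F$ be the lift of $\F_1$ to $M_1\times\T^k$ defined by $dc=e\,\varpi$, where $c\in\T^k$. Its leaves cover those of $\F_1$. Its holonomy maps are those of $\F_1$ combined with translations of $\T^k$, and they include $(b,c)\mapsto(b,c+e)$. So $\F$ is minimal, and its only transverse invariant measure is the product of that of $\F_1$ with the Haar measure. The harmonic measure lifts in the same way.

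In all cases $\F$ has two distinct harmonic measures. They are projections of two distinct elements of $\M^+$, so $h_s^+$ is not uniquely ergodic. Finally, every leaf contains a copy of $\Gamma$, which is an essential loop with trivial holonomy. By \cite{ADMV16}, the horocycle flow of a minimal foliation with such a loop is minimal.
\end{proof}

\end{document}
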